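\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb E}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\tmix}{t_{\rm mix}}

\begin{document}
\title{Mixing of the Gibbs sampler on an order polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The order polytope of a poset consists of its order preserving maps to the unit interval. The Gibbs sampler on this polytope repeatedly redraws one coordinate, uniformly between its neighbours. For every poset on $n$ elements the relaxation time is shown to be at most three times that of the totally ordered set, and the mixing time from any starting point to be $O(n^2\log^3 n)$. In the worst case this is optimal up to a factor $\log^2 n$. A second bound, adapted to the poset, is given in terms of the degree of the Hasse diagram and ratios of numbers of linear extensions. It determines, up to logarithms, the mixing time of a continuous monotone hypersurface in a periodic slab of any dimension, and it gives mixing after a nearly linear number of updates on the Boolean lattice.
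\end{abstract}

\maketitle

\section{Introduction}
Consider $n\ge 2$ particles in the unit interval, labelled by the elements of a partially ordered set $P$ and required to respect its order. The allowed configurations form the order polytope
\[
\mathcal O(P)=\{x\in[0,1]^P : x_u\le x_v \text{ whenever } u\le v\},
\]
on which we put the uniform probability measure $\mu$. Planar posets such as a product of two chains give interlacing particles on parallel lines, as in the bead model \cite{Bo09}. In general, sorting the coordinates of a sample from $\mu$ gives a uniformly random linear extension of $P$ \cite{St86}.

With the other particles held fixed, particle $v$ is free to move in $[\ell_v,r_v]$, where
\[
\ell_v=\max\big(\{0\}\cup\{x_u: v \text{ covers } u\}\big),\qquad
r_v=\min\big(\{1\}\cup\{x_w: w \text{ covers } v\}\big).
\]
Write $L_v=r_v-\ell_v$. In the Gibbs sampler each $v$ carries a Poisson clock of rate one, and when it rings $x_v$ is replaced by $\ell_v+UL_v$, with $U$ a fresh uniform variable on $[0,1]$. One unit of time thus corresponds to $n$ updates. The relaxation time $\trel$ is the inverse of the spectral gap. The mixing time $\tmix$ is the first time at which the total variation distance to $\mu$ is at most $1/4$ for every starting point.

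When $P$ is totally ordered the process is well understood. The order of its mixing time was found by Randall and Winkler \cite{RW05}, and Caputo, Labb\'e and Lacoin \cite{CLL20} proved that
\begin{equation}\label{chain}
\trel=\Big(1-\cos\frac{\pi}{n+1}\Big)^{-1},\qquad \tmix\sim\frac{n^2\log n}{\pi^2}.
\end{equation}
Huber \cite{Hu14} used the sampler to generate linear extensions, and proved that it is fast for posets of height two and bounded degree. On other posets it has performed well in experiments \cite{TKNK18}, and the need for mixing bounds that are sensitive to the instance is pointed out in \cite{TNK17}. To our knowledge the only bounds covering all posets are those for coordinate hit-and-run in a general convex body \cite{LV23,NS22,NRS23}, which are polynomials of much higher degree than (\ref{chain}). This is in contrast to the discrete chain of adjacent transpositions on linear extensions, whose worst case behaviour has long been known \cite{BD99,Wi04}.

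Our purpose is to determine the worst case for the Gibbs sampler, and to give a bound which adapts to $P$. We will show that for every poset
\begin{equation}\label{res1}
\trel\le 3\Big(1-\cos\frac{\pi}{n+1}\Big)^{-1},\qquad \tmix\le Cn^2\log^3n .
\end{equation}
Here and below $C$ denotes an absolute constant. By (\ref{chain}) the first bound is sharp up to the factor $3$, and the second up to a factor of order $\log^2n$. For the adaptive bound let $e(P)$ be the number of linear extensions, let $\Delta\ge1$ bound the degrees in the Hasse diagram, and set
\begin{equation}\label{kappa}
F_v=\frac{n\,e(P\setminus v)}{e(P)},\qquad
\kappa=\max_{v\in P}\,F_v\min(\E x_v,\,1-\E x_v),
\end{equation}
where $\E$ refers to $\mu$. We will show that
\begin{equation}\label{res2}
\frac{n\log 2}{6\sum_v F_v^{-2}}\le \tmix\le C\Delta^7\kappa^2\log^7n .
\end{equation}
For a periodic slab of $\mathbb Z^d$ of thickness $H$ both sides are $H^2$ up to logarithms, whatever the dimension $d$. We make no claim that the powers of $\Delta$ and $\log n$ are optimal.

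In Section 2 we collect properties of $\mu$, the main one being a product bound for the probability that several particles lie in a given interval. The relaxation time is treated in Section 3. In Section 4 the unit interval is cut into thin slabs, and the particles are prevented from crossing the walls between them. By the censoring inequality of Peres and Winkler \cite{PW13} this can only slow the process down. The use of censoring and local equilibration to move a monotone barrier follows Caputo, Martinelli and Toninelli \cite{CMT12}. What makes it work for an arbitrary poset is that our barriers are reparametrizations of $\mu$ itself. They evolve by an explicit linear recursion in one dimension, and only equilibrium estimates are needed to control them. The mixing bounds are deduced in Section 5, and graded posets are taken up in Section 6. A lemma on projections is proved in the Appendix.

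\section{Equilibrium measure}
The polytope $\mathcal O(P)$ is the union of $e(P)$ congruent simplices, one for each linear extension \cite{St86}. Its volume is therefore $e(P)/n!$. Moreover, under $\mu$ the linear extension $\sigma$ induced by $x$ is uniform and is independent of the sorted values $z_1<\dots<z_n$, and the latter are the order statistics of $n$ independent uniform variables.

We require two classical facts from convexity. Berwald's inequality \cite{Be47} implies that if $g\ge0$ is concave on a convex body, then its averages over the body satisfy
\begin{equation}\label{berwald}
\langle g^k\rangle\le k!\,\langle g\rangle^k\qquad(k=1,2,\dots).
\end{equation}
Pr\'ekopa's theorem \cite{Pr73} states that integrating a log-concave function over some of its variables leaves a log-concave function of the others.

\begin{lemma}\label{moments}
For $v\in P$, $k\ge1$ and $t>0$ we have
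\[
\E\frac1{L_v}=F_v\le n,\qquad \E L_v^k\le\frac{(k+1)!}{F_v^k},\qquad
\mu(x_v\ge t\,\E x_v)\le2e^{-t/2}.
\]
The last bound also holds with $1-x_v$ in place of $x_v$. Furthermore $\frac12\le\kappa\le n$.
\end{lemma}
\begin{proof}
Deleting the coordinate $v$ projects $\mathcal O(P)$ onto $\mathcal O(P\setminus v)$, with fibres of length $L_v$. In terms of the uniform average over $\mathcal O(P\setminus v)$ this gives $\langle L_v\rangle=1/F_v$ and $\E L_v^k=\langle L_v^{k+1}\rangle/\langle L_v\rangle$. The case $k=-1$ is the first formula. Since $L_v$ is concave, (\ref{berwald}) gives the moment bound. Every linear extension of $P\setminus v$ extends to one of $P$, so $F_v\le n$.

Applying (\ref{berwald}) to $x_v$ on $\mathcal O(P)$ shows $\E\exp(x_v/2\E x_v)\le2$, and the tail bound follows. The same applies to $1-x_v$. Finally $\E x_v\ge\E(x_v-\ell_v)=\frac12\E L_v\ge1/(2F_v)$ by Jensen's inequality, and likewise for $1-\E x_v$.
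\end{proof}

The next result shows that, as far as upper bounds are concerned, non-adjacent particles behave as though they were independent.

\begin{prop}\label{product}
Let $S\subset P$ contain no two elements adjacent in the Hasse diagram. For any interval $I$,
\[
\mu(x_v\in I \text{ for all } v\in S)\le\prod_{v\in S}e\,|I|\,F_v .
\]
\end{prop}
\begin{proof}
The polytope is cut out by the covering relations and the bounds $0$ and $1$. Given the coordinates $y$ outside $S$, the $x_v$ with $v\in S$ are thus independent and uniform on intervals of length $L_v(y)$. The probability in question is therefore at most $|I|^{|S|}\,\E\prod_{v\in S}L_v^{-1}$.

Let $K$ be the projection of $\mathcal O(P)$ on the coordinates $y$. For $\tau\in[0,\infty)^S$ put
\[
V(\tau)=\int_K\prod_{v\in S}\big(L_v(y)+\tau_v\big)\,dy
=V(0)\,\E\prod_{v\in S}\Big(1+\frac{\tau_v}{L_v}\Big).
\]
The integrand is log-concave in $(y,\tau)$, so $\log V$ is concave by Pr\'ekopa's theorem. Its gradient at $0$ is $(F_v)_{v\in S}$, and hence $V(\tau)\le V(0)\exp\sum_v F_v\tau_v$. The choice $\tau_v=1/F_v$ gives $\E\prod_v L_v^{-1}\le\prod_v eF_v$.
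\end{proof}

\section{Spectral gap}
Let $E_v$ be conditional expectation given all coordinates but $x_v$. The sampler has generator $\sum_v(E_v-1)$, and $\trel$ is the least constant such that $\Var f\le\trel\,\mathcal E(f)$ for all $f\in L^2(\mu)$, where
\[
\mathcal E(f)=\sum_v\|f-E_vf\|^2 .
\]
We will treat the sorted values and the linear extension separately. For the values, let $\Pi_k$ $(1\le k\le n)$ be conditional expectation given all $z_j$ with $j\ne k$. For the linear extension, let $\tau_k$ $(1\le k<n)$ exchange the elements in positions $k$ and $k+1$ if they are incomparable, and do nothing otherwise. Put $\Pi_k'=\frac12(1+\tau_k)$ and $\gamma=1-\cos\frac{\pi}{n+1}$. Then for functions $g(z)$ and $h(\sigma)$,
\begin{equation}\label{twogaps}
\gamma\Var g\le\sum_{k=1}^n\|g-\Pi_kg\|^2,\qquad
\gamma\Var h\le\sum_{k=1}^{n-1}\|h-\Pi'_kh\|^2 .
\end{equation}
These inequalities are essentially contained in \cite{CLL20} and \cite{Wi04} respectively. A proof of both is given in the Appendix.

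\begin{thm}\label{gap}
For every poset on $n$ elements,
\[
\frac{n}{6\sum_vF_v^{-2}}\le\trel\le\frac3\gamma\le\frac32(n+1)^2 .
\]
\end{thm}
\begin{proof}
The function $f=\sum_vx_v$ has variance $n/12$ and $\mathcal E(f)=\frac1{12}\sum_v\E L_v^2$. The lower bound thus follows from Lemma \ref{moments}.

For the upper bound write $\Var f=\E\Var(f\,|\,\sigma)+\Var h$, with $h=\E(f\,|\,\sigma)$. Let $x_{-v}$ denote the coordinates other than $x_v$. The first inequality of (\ref{twogaps}), applied for fixed $\sigma$, gives
\[
\gamma\,\E\Var(f\,|\,\sigma)\le\sum_v\E\Var(f\,|\,x_{-v},\sigma)\le\mathcal E(f).
\]
By the second inequality it remains to show that $\sum_k\|h-\Pi_k'h\|^2\le2\mathcal E(f)$.

Let $\tau_k$ act on configurations by $(\sigma,z)\mapsto(\tau_k\sigma,z)$. By Jensen's inequality, $\|h-\Pi'_kh\|^2\le\|\frac12(f-f\circ\tau_k)\|^2$. Condition on the set $\{v,w\}$ of elements in positions $k,k+1$ and on all other coordinates. If $v,w$ are comparable there is no contribution. If they are not, then $x_v,x_w$ are independent and uniform on $(z_{k-1},z_{k+2})$, where $z_0=0$ and $z_{n+1}=1$, and $\tau_k$ exchanges them. The contribution is then at most the conditional variance of $f$. By the Efron--Stein inequality this is at most the mean variance of $f$ in $x_v$ over this window, plus the same for $x_w$.

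Now collect the terms belonging to a given $v$, and fix $x_{-v}$. Let $y_1<\dots<y_{n-1}$ be the sorted values of $x_{-v}$, with $y_0=0$ and $y_n=1$. The term of index $k$, when present, is the conditional probability of the window $x_v\in(y_{k-1},y_{k+1})$ multiplied by the variance of $f$ on that window. Windows whose indices have the same parity are disjoint. By the law of total variance the sum over $k$ is therefore at most $2\Var(f\,|\,x_{-v})$. Averaging and summing over $v$ gives $2\mathcal E(f)$, as required. The last inequality in the statement is $1-\cos t\ge2t^2/\pi^2$ on $[0,\pi]$.
\end{proof}

Any reversible process satisfies $\tmix\ge\trel\log2$. Thus Theorem \ref{gap} contains the first bound of (\ref{res1}) and the lower bound of (\ref{res2}).

\section{Censored dynamics}
The sampler is monotone: if two copies use the same clocks and the same variables $U$, then their coordinatewise order is preserved. This remains true if the upper copy runs on $c\,\mathcal O(P)$ with $c\ge1$, that is, with its ceiling raised from $1$ to $c$. In this section $T_t$ is the semigroup of the sampler on $c\,\mathcal O(P)$, and ``increasing'' is meant in the weak sense.

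Cut $[0,c]$ into finitely many intervals, to be called slabs, each containing its lower endpoint. In the censored dynamics, $x_v$ is redrawn uniformly from the intersection of $[\ell_v,r_v]$ with the slab that currently contains it. Denote the corresponding semigroup by $S_t$. We need the following form of the inequality of \cite{PW13}.

\begin{lemma}\label{censor}
Let $\nu$ have a bounded increasing density $f$ with respect to the uniform measure on $c\,\mathcal O(P)$. Then $\nu(T_tg)\le\nu(S_tg)$ for every bounded increasing $g$.
\end{lemma}
\begin{proof}
Let $R_v$ be the censored update at $v$. Both $E_v$ and $R_v$ are conditional expectations, and $E_vR_v=E_v$. Both map increasing functions to increasing functions, because the endpoints of the interval used are increasing in the configuration. Two increasing functions of the single variable $x_v$ are positively correlated, so in $L^2$ of the uniform measure
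\[
(E_vf,g)=(E_vR_vf,g)\le(R_vf,g).
\]
Condition on the sequence $v_1,\dots,v_k$ of clock rings. In $(E_{v_k}\cdots E_{v_1}f,g)$ replace $E_{v_i}$ by $R_{v_i}$ for $i=1,\dots,k$ in turn. Each replacement is an instance of the last inequality, for the increasing functions $R_{v_{i-1}}\cdots R_{v_1}f$ and $E_{v_{i+1}}\cdots E_{v_k}g$.
\end{proof}

\subsection*{The barriers}
Put $N=\max(n,N_0)$, where $N_0$ is a sufficiently large absolute constant, and take $c=1+N^{-10}$. Let $N^{-4}\le\eta\le1$ and $s(t)=1/(1+e^{-t})$. With $J$ the least positive integer such that $s((2-J)\eta)\le N^{-22}$, introduce the nodes and intervals
\[
u_{-J}=0,\qquad u_J=1,\qquad u_j=s(j\eta),\quad I_j=[u_{j-1},u_{j+1}]\qquad(|j|<J).
\]
The nodes are symmetric about $1/2$. We have $2J\le N^5$ and $N^{-23}\le u_{1-J}\le N^{-22}$, while the two end intervals $I_{\pm(J-1)}$ have length at most $N^{-22}$.

By a cluster of $x$ we mean a connected component, in the Hasse diagram, of one of the sets $\{v:x_v\in I_j\}$. Our hypothesis for the rest of this section is that, for some $m\ge1$,
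\begin{equation}\label{H}
\mu(\text{some cluster has more than $m$ elements})\le N^{-20}.
\end{equation}

Call a function $q:[0,1]\to[0,c]$ admissible if it is continuous, concave and linear between nodes, has $q(0)=0$ and $q(1)=c$, and has all slopes in $[N^{-10},2N^{23}]$. Let $\mu_q$ be the law of $(q(x_v))_{v\in P}$ when $x$ has law $\mu$. Its density on $c\,\mathcal O(P)$ is proportional to
\begin{equation}\label{dens}
\prod_v\rho(y_v),\qquad \rho=(q^{-1})',
\end{equation}
and this is increasing because $q$ is concave. For $p\in\{0,1\}$ define $A_pq$ by replacing $q$ with its chord on every $I_j$ with $j\equiv p \pmod 2$. This operation averages neighbouring slopes, so $A_pq$ is again admissible.

\begin{lemma}\label{round}
Assume (\ref{H}) and let $\tau=240\,m^3\log N$. For admissible $q$, $p\in\{0,1\}$ and increasing $g$ with values in $[0,1]$,
\[
\mu_q(T_\tau g)\le\mu_{A_pq}(g)+2N^{-20}.
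\]
\end{lemma}
\begin{proof}
Place the walls between slabs at the points $q(u_j)$ with $|j|<J$ and $j\not\equiv p$. By Lemma \ref{censor} it suffices to show that $\mu_qS_\tau$ is within $2N^{-20}$ of $\mu_{A_pq}$ in total variation.

The assignment of particles to slabs is conserved by $S_t$. It has the same law under $\mu_q$ and $\mu_{A_pq}$, since $q$ and $A_pq$ agree at the nodes that define the walls. Given the assignment, $\mu_{A_pq}$ is uniform, since its function $\rho$ in (\ref{dens}) is constant on each slab.

Fix the assignment, and split the particles of each slab into connected components of the Hasse diagram. Constraints between different slabs hold automatically. The set of allowed configurations is therefore a product of rescaled order polytopes, one for each component, and the censored dynamics consists of independent Gibbs samplers on the factors. The preimage under $q$ of each slab lies in some $I_j$. So by (\ref{H}), except for assignments of total probability $N^{-20}$, every component has at most $m$ elements.

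For such an assignment the initial law (\ref{dens}) is a product over the components. Since $\max\rho/\min\rho\le N^{34}$, each factor has density at most $N^{34m}$ with respect to its uniform measure, and hence $L^2$ norm at most $N^{17m}$. Its relaxation time is at most $6m^2$ by Theorem \ref{gap} (for a single particle it is $1$). At time $\tau$ each factor is therefore within $N^{17m}e^{-\tau/6m^2}\le N^{-23}$ of uniform. There are at most $N$ factors, and the lemma follows.
\end{proof}

\subsection*{Passage to equilibrium}
Iterating Lemma \ref{round} moves the barrier from the top of the polytope down to $\mu$.

\begin{prop}\label{criterion}
If (\ref{H}) holds then $\tmix\le C\eta^{-2}m^3\log^2N$.
\end{prop}
\begin{proof}
Let $q_0$ be the admissible function with $q_0(u_j)=1+N^{-10}u_j$ for $j>-J$. Put $q_k=(A_1A_0)^kq_0$ and $w_k(u)=q_k(u)-cu$. We first show that $w_k$ decays.

Set $\phi(u)=\sqrt{u(1-u)}$. With $u=s(t)$ we have $u/\phi=e^{t/2}$ and $(1-u)/\phi=e^{-t/2}$. For any affine function of $u$, its ratio to $\phi$ at $t$ is thus the mean of the ratios at $t\pm\eta$, divided by $\cosh(\eta/2)$. It follows that for $|j|\le J-2$ the chord of $\phi$ over $I_j$ takes at $u_j$ the value $\phi(u_j)/\cosh(\eta/2)$. For $j=\pm(J-1)$ the interval $I_j$ is longer than the corresponding logistic one, so by concavity the value is smaller still.

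Initially $w_0\le N^{12}\phi$ at the nodes. Every interior node is updated by one of $A_0,A_1$, so by induction $w_k\le N^{12}\phi/\cosh^k(\eta/2)$ at the nodes. As $\log\cosh(\eta/2)\ge\eta^2/10$, we obtain
\[
w_R\le N^{-10}\qquad\text{for}\quad R=\lceil220\,\eta^{-2}\log N\rceil\le N^9 .
\]

Let $t_0=2R\tau$ and $g(y)=(cn)^{-1}\sum_vy_v$. The functions $T_tg$ are increasing with values in $[0,1]$, so $2R$ applications of Lemma \ref{round} give
\[
\mu_{q_0}(T_{t_0}g)\le\mu_{q_R}(g)+4N^{-11}
=\frac1c\int_0^1q_R(u)\,du+4N^{-11}\le\frac12+N^{-10}+4N^{-11}.
\]
A sample of $\mu_{q_0}$ has all coordinates at least $1$, except with probability $nu_{1-J}\le N^{-21}$. Let $X^+$ be the sampler on $\mathcal O(P)$ started with all coordinates $1$. By monotonicity,
\[
\frac1n\,\E\sum_vX_v^+(t_0)\le\frac12+N^{-9}.
\]
The map $x\mapsto1-x$ reverses the order of $P$ and preserves (\ref{H}). For the sampler $X^-$ started with all coordinates $0$, the same average is therefore at least $\frac12-N^{-9}$.

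Now run $X^+$, $X^-$, a copy $X$ from an arbitrary starting point, and a stationary copy $Y$, all with the same clocks and variables $U$. Both $X$ and $Y$ lie between $X^-$ and $X^+$. With $\delta=N^{-5}$, Markov's inequality shows that $\|X(t_0)-Y(t_0)\|_\infty\le\delta$ except with probability $2N^{-3}$.

For a further time $t_1=2\log N$ keep the same clocks for $X$ and $Y$, but couple each update maximally. As long as all updates have agreed, the distance stays at most $\delta$. The endpoints of the two intervals at $v$ then differ by at most $\delta$, so the next update at $v$ disagrees with probability at most $2\delta/L_v(Y)$. Since $Y$ is stationary, Lemma \ref{moments} bounds the probability of any disagreement by $2\delta t_1\sum_vF_v\le2\delta t_1N^2$. All clocks ring in this period except with probability $Ne^{-t_1}$. Hence $X=Y$ at time $t_0+t_1$ with probability at least $3/4$.
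\end{proof}

\section{Mixing time}
It remains to find $\eta$ and $m$ for which (\ref{H}) holds. Since $s'=s(1-s)$ and $|(\log s')'|\le1$, for $|j|\le J-2$ we have
\begin{equation}\label{length}
|I_j|\le\frac\eta2,\qquad |I_j|\le2e^2\eta\,u(1-u)\quad\text{for every }u\in I_j .
\end{equation}
The first bound also holds for the two end intervals. For a general poset it is enough to count all the particles in each interval.

\begin{thm}\label{worst}
For every poset on $n\ge2$ elements, $\tmix\le Cn^2\log^3n$.
\end{thm}
\begin{proof}
Take $\eta=N^{-1}\log N$ and $m=\lceil30\log N\rceil$. The number of coordinates in $I_j$ is binomial with mean at most $\frac12\log N$. It exceeds $m$ with probability at most $(e\log N/2m)^m\le N^{-30}$. A union bound over $j$ gives (\ref{H}), and Proposition \ref{criterion} applies.
\end{proof}

When the degrees are small, an interval may contain many particles and still break up into small clusters.

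\begin{thm}\label{adaptive}
For every poset on $n\ge2$ elements, $\tmix\le C\Delta^7\kappa^2\log^7n$.
\end{thm}
\begin{proof}
We may assume $\Delta\le n$. Put
\[
\Lambda=50\log N,\qquad \eta=\frac1{2e^5\Delta^2\kappa\Lambda},\qquad
k=\lceil30\log N\rceil,\qquad m=(\Delta+1)k .
\]
By Lemma \ref{moments}, $N^{-4}\le\eta\le1$. The same lemma shows that, except with probability $4N^{-24}$, every $v$ satisfies
\begin{equation}\label{typical}
x_v(1-x_v)\le\Lambda\min(\E x_v,\,1-\E x_v).
\end{equation}
Except with probability $2N^{-21}$, the two end intervals contain no particle.

Fix $|j|\le J-2$. If $x_v\in I_j$ and (\ref{typical}) holds, then by (\ref{length}) $v$ belongs to the deterministic set
\[
V_j=\{v:\ |I_j|F_v\le2e^2\eta\Lambda\kappa\}=\{v:\ |I_j|F_v\le e^{-3}\Delta^{-2}\}.
\]
We now use a counting device of Alon \cite{Al91}. A connected set with more than $m$ elements contains a set $S$ of $k$ pairwise non-adjacent elements which is connected in the square of the Hasse diagram. Indeed, $S$ can be built greedily. The elements already chosen and their neighbours number at most $m$, so some element of the connected set lies at distance exactly two from those chosen.

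The square of the diagram has degree at most $\Delta^2$, so it has at most $n(e\Delta^2)^k$ connected sets of size $k$. By Proposition \ref{product}, the probability that some such $S\subset V_j$, with pairwise non-adjacent elements, has all its coordinates in $I_j$ is at most
\[
n(e\Delta^2)^k(e^{-2}\Delta^{-2})^k\le N^{-29}.
\]
Summing over $j$ gives (\ref{H}). The bound of Proposition \ref{criterion} is then of order $\Delta^4\kappa^2\log^2N\cdot\Delta^3\log^3N\cdot\log^2N$.
\end{proof}

\section{Graded posets}
Suppose that all maximal chains of $P$ have $H$ elements, so that $P$ splits into $H$ levels, of sizes $n_1,\dots,n_H$ say. Edelman, Hibi and Stanley \cite{EHS89} proved that if an antichain $A$ meets every maximal chain, then $\sum_{v\in A}e(P\setminus v)=e(P)$. Each level is such an antichain. So if the automorphism group of $P$ is transitive on every level, then
\begin{equation}\label{force}
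F_v=n/n_k\qquad\text{for $v$ in level $k$}.
\end{equation}

\begin{cor}\label{graded}
Let $P$ be graded with $H$ levels, and let its automorphism group be transitive on each level. If the levels all have the same size, then
\[
\frac{\log2}{6}\,H^2\le\tmix\le C\Delta^7H^2\log^7n .
\]
If the sequence $n_1,\dots,n_H$ is merely unimodal, then $\tmix\le C\Delta^7H^2\log^9n$.
\end{cor}
\begin{proof}
In the first case (\ref{force}) gives $F_v=H$ for all $v$, so $\kappa\le H$ and (\ref{res2}) applies.

In the second case let $M=\max_wF_wL_w$. By Lemma \ref{moments}, $\E e^{F_wL_w/2}\le4$, and hence $\E M\le2\log(4n)$. Let $v$ be in level $k$, and descend from $v$ by passing each time to the lower cover with the largest coordinate. This shows
\[
x_v\le M\sum_{j\le k}n_j/n .
\]
If $n_j\le n_k$ for all $j\le k$, it follows that $F_v\E x_v\le2H\log(4n)$. Otherwise $n_j\le n_k$ for all $j\ge k$, and ascending from $v$ gives the same bound for $F_v(1-\E x_v)$. Thus $\kappa\le2H\log(4n)$, and Theorem \ref{adaptive} applies.
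\end{proof}

As a first example take the points $v\in\mathbb Z^d$ with $1\le v_1+\dots+v_d\le H$, ordered coordinatewise. Identify points which differ by $W$ times an integer vector of coordinate sum zero. The resulting poset has $n=HW^{d-1}$ and $\Delta\le2d$, and the translations act transitively on its levels. A sample of $\mu$ is a continuous monotone height function, periodic along the slab and confined between $0$ and $1$. For $d=2$ this is a bead configuration on a cylinder, and for $d=3$ it is a continuous analogue of a solid partition. According to Corollary \ref{graded}, in every fixed dimension
\[
\frac{\log 2}{6}\,H^2\le\tmix\le C d^7H^2\log^7n .
\]
Diffusive bounds of this kind were obtained in \cite{Wi04,CMT12} for monotone surfaces over a two dimensional base, by arguments that draw on the special structure of lozenge tilings.

As a second example take the lattice of subsets of a $D$ element set, for which $n=2^D$, $\Delta=D$ and $H=D+1$. The corollary gives $\tmix\le CD^{18}$. A nearly uniform linear extension of the Boolean lattice is thus produced by $O(n\log^{18}n)$ updates followed by a sort.

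We have not determined the mixing time for a box $\{1,\dots,H\}^d$ with $d\ge3$, where the levels are not homogeneous. By Theorem \ref{adaptive}, an upper bound $H^2$ up to logarithms would follow from the equilibrium estimate that $\kappa$ is at most $H$ up to logarithms.

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
We prove (\ref{twogaps}) by the method of angles between subspaces, as in \cite{Ka11}. Let $\Pi_1,\dots,\Pi_r$ be orthogonal projections on a real Hilbert space. Suppose that $\Pi_k$ and $\Pi_l$ commute for $|k-l|\ge2$, and that
\begin{equation}\label{angle}
\|\Pi_k\Pi_{k+1}-\Pi_k\wedge\Pi_{k+1}\|\le\tfrac12,
\end{equation}
where $\wedge$ denotes projection on the intersection of the ranges. The left side is the cosine of the angle between the two ranges, and it is unchanged on passing to their orthogonal complements \cite{De95}. With $Q_k=1-\Pi_k$ and $a_k=\|Q_kf\|$ it follows that $(Q_kf,Q_{k+1}f)\ge-\frac12a_ka_{k+1}$. Also $(Q_kf,Q_lf)\ge0$ for $|k-l|\ge2$. For $Q=\sum_kQ_k$ we therefore have
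\[
\|Qf\|^2\ge\sum_ka_k^2-\sum_ka_ka_{k+1}
\ge\Big(1-\cos\frac\pi{r+1}\Big)\sum_ka_k^2
=\Big(1-\cos\frac\pi{r+1}\Big)(f,Qf).
\]
So the non-zero spectrum of $Q$ is at least $1-\cos\frac\pi{r+1}$. In both cases of (\ref{twogaps}) we have $r\le n$, the kernel of $Q$ consists of the constants, and non-adjacent projections commute. Only (\ref{angle}) needs checking.

For the order statistics, condition on all $z_j$ with $j\ne k,k+1$. After rescaling, the three gaps between $z_{k-1}$ and $z_{k+2}$ form a uniform point $(b_1,b_2,b_3)$ of the simplex. The two projections are conditional expectation given $b_3$ and given $b_1$. Since
\[
\E(b_1^j\,|\,b_3)=\frac{(1-b_3)^j}{j+1},
\]
the self-adjoint operator taking a function of $b_1$ to its conditional expectation given $b_3$ is triangular on polynomials, with eigenvalues $(-1)^j/(j+1)$. On the complement of the constants its norm is $\frac12$.

For the linear extensions, an orbit of $\tau_k$ and $\tau_{k+1}$ is the set of linear extensions of a poset with three elements, and has size $1$, $2$, $3$ or $6$. In the first two cases the projections commute. In the other two, $\tau_k$ and $\tau_{k+1}$ act as the Coxeter generators of the symmetric group $S_3$. The projections then commute in the one dimensional irreducible representations, while in the two dimensional one their ranges are lines at an angle $\pi/3$. This gives (\ref{angle}).

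\end{document}
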